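# Semi-algebraic discreteness certificates cover almost every representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elzenaar covers the quasiconformal deformation space of a geometrically finite Kleinian group by semi-algebraic sets carrying algebraically varying fundamental domains. We obtain a cover of almost all of the ambient representation variety, by sets that certify either discreteness or indiscreteness. The main step is that geometrically infinite groups form a set of Lebesgue measure zero. In particular, the boundaries of the Riley slice, the Maskit slice, Schottky space, quasi-Fuchsian space and the Bers embedding of a closed surface have measure zero.

## 1. Results

Let $G$ be a torsion-free, non-elementary, geometrically finite Kleinian group, lifted to $\mathrm{SL}_2\mathbb C$, with underlying group $\Gamma$. Consider the variety of representations of $\Gamma$ in which the parabolics of $G$ keep trace $\pm2$, and let $\mathcal R$ be its irreducible component containing $G$. The quasiconformal deformations of $G$ form an open set $\mathcal Q\subset\mathcal R$, whose image in the character variety is $\mathrm{QH}(G)$. "Null" refers to Lebesgue measure on the smooth locus.

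**Previous results.** Elzenaar [E, Main Theorem 2] covers $\mathrm{QH}(G)$ by countably many open semi-algebraic sets, on each of which a fundamental domain on the sphere varies algebraically. This gives a semi-algorithm that halts on $\mathrm{QH}(G)$. Riley's algorithm [R] certifies geometric finiteness, and Jørgensen's inequality [J] certifies indiscreteness; see [K3].

None of these tests halts on a geometrically infinite group. Such groups are nowhere dense by Sullivan [S], but discreteness is undecidable in the Blum–Shub–Smale model by Kapovich [K2]. For free groups, almost every representation is either dense, or discrete and faithful [Mi, Lemma 2.1]. These results allow the uncertified set to have positive measure. I know of no earlier result excluding this, even for the Riley slice.

**Theorem A.** *There are increasing sequences of open semi-algebraic sets $Y_n,Z_n\subset\mathcal R$, computable from $n$, with the following properties.*

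1. *Every $\rho\in Y_n$ is discrete and faithful. It has a fundamental polyhedron in $\mathbb H^3$, and hence a fundamental domain on the sphere, cut out by a fixed finite list of inequalities whose coefficients are real polynomials in $\rho$. Every compact subset of $\mathcal Q$ lies in a single $Y_n$.*
2. *Every $\rho\in Z_n$ has indiscrete image.*
3. *The complement of $\bigcup_n(Y_n\cup Z_n)$ in $\mathcal R$ is null.*

Parts 1 and 2 are uniform versions of the classical certificates. We use Dirichlet polyhedra, so our sets are not indexed by laminations as in [E]. The new assertion is part 3, which rests on the next theorem. Write $B(r)$ for the closed ball of radius $r$ about $0\in\mathbb C^d$.

**Theorem B.** *Let $\Gamma$ be any finitely generated torsion-free group and $\rho_t:\Gamma\to\mathrm{SL}_2\mathbb C$ a holomorphic family defined near $0\in\mathbb C^d$. Suppose that $\rho_0$ is discrete, faithful and geometrically infinite. Suppose that the image of the derivative $\mathbb C^d\to H^1(\Gamma;\operatorname{Ad}\rho_0)$ contains every class along which the traces of all parabolics of $\rho_0(\Gamma)$ have zero derivative.*

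*Then there are $\delta>0$ and $r_k\to0$ such that $B(r_k)$ contains a ball of radius $\delta r_k$ in which no $\rho_t$ is discrete and faithful.*

**Corollary C.**

1. *The boundary of $\mathrm{QH}(G)$ is null.*
2. *An algorithm decides discreteness for almost every $\rho\in\mathcal R$, and returns a fundamental polyhedron in the discrete case.*
3. *For $k\ge2$, Haar-almost every $k$-tuple in $\mathrm{PSL}_2\mathbb C$ generates either a Schottky group or a dense subgroup.*
4. *For every closed Riemann surface of genus at least two, the boundary of the Bers embedding is null.*

By [K2], "almost every" cannot in general be replaced by "every" in part 2.

To prove Theorem B we sweep out a long piece of a degenerate end. If the conclusion fails, traces of the loops encountered have subexponentially growing derivatives (§3). An $L^2$ estimate forces exponential growth (§4). The second step is in the spirit of geometric inflexibility [Mc, BB].

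## 2. Sweepouts and frames

In §§2–4 we work in the setting of Theorem B. Identify $\Gamma$ with $\rho_0(\Gamma)$ and put $M=\mathbb H^3/\Gamma$. Positive constants $c,C$ may depend on the family, but not on the sweepout or on the number $\varepsilon$ chosen below. Subscripts indicate further dependence.

### 2.1 Pairs of matrices

For $a,b\in\mathrm{SL}_2\mathbb C$, the four vectors $1,a,b,ab\in M_2\mathbb C$ have determinant $\pm(\operatorname{tr}[a,b]-2)$. An irreducible pair with $(\operatorname{tr}a,\operatorname{tr}b,\operatorname{tr}ab)=(x,y,\zeta+\zeta^{-1})$ is conjugate to
$$\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad\begin{pmatrix}0&\zeta\\-\zeta^{-1}&y\end{pmatrix}.\tag{1}$$

Let $\mathcal J\subset\mathbb C^3$ be the set of trace triples of pairs generating non-elementary torsion-free Kleinian groups. By [JK], an algebraic limit of such groups is discrete and non-elementary, and maps homomorphically onto all late approximants. With (1), this shows that $\mathcal J$ is closed. On $\mathcal J$ we have $\operatorname{tr}[a,b]\ne2$, and no coordinate lies in $(-2,2)$.

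### 2.2 Sweepouts

By tameness [A, CG], a geometrically infinite end of the non-cuspidal part of $M$ has a product neighbourhood. Extend it vertically into the adjoining cusps. This gives an open set $\mathcal E\cong S\times(0,\infty)$, where $S$ is a surface of finite type. We use the following form of Canary's filling theorem.

**Sweepout theorem** [C1, C2]. *For each smaller such neighbourhood $\mathcal E'$ there is a compact $K_0\subset M$ with the following property. For every compact $K_1\subset M$ there are a continuous path $\sigma_s$, $0\le s\le1$, of finite-area hyperbolic metrics on $S$ and a proper homotopy of 1-Lipschitz maps $f_s:(S,\sigma_s)\to\mathcal E'$. These maps are properly homotopic in $\mathcal E$ to a level surface, $f_0(S)$ meets $K_0$, and $f_1(S)$ misses $K_1$.*

Indeed, simplicial hyperbolic surfaces in this homotopy class exit the end. As in the proof of the filling theorem, one interpolates from a distant one towards a fixed one and stops on reaching a fixed level. Ahlfors' lemma replaces the singular metrics by hyperbolic ones, as in [Br, §4].

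Fix such a sweepout. Bers' theorem gives times $0=s_0\le\dots\le s_{m+1}=1$ and pants decompositions $P_0,\dots,P_m$ such that $P_k$ has bounded length for $s\in[s_k,s_{k+1}]$. We may assume that consecutive decompositions differ by an elementary move. To see this, note that two bounded decompositions of one surface form one of finitely many topological configurations, and can be joined inside the subsurface they fill (compare [Br]).

Move $k$ takes place at time $s_k$. It replaces a curve by a crossing curve inside a one-holed torus or four-holed sphere $\Sigma_k$. Fix generators of the fundamental group in each of these two models. Since the two curves fill $\Sigma_k$, the generators are represented by loops of bounded length at a common point.

A *standard pair* is a free basis of the stabiliser of a lifted pair of pants that consists of two boundary elements. Each pair of pants has finitely many standard pairs up to conjugacy. Each standard pair of $P_k$ is represented by loops of bounded length at a common point.

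We take $\mathcal E'$ far enough out that a large neighbourhood of its non-cuspidal part, together with all Margulis tubes near that neighbourhood, lies well inside $\mathcal E$. The size required depends only on $S$. The homotopies taking our bounded loops to points, closed geodesics or cusps then stay in $\mathcal E$, whose fundamental group is $\pi_1S$. Consequently, even for a compressible end, standard pairs map to non-commuting pairs in $\Gamma$, and the curves of $P_k$ map to primitive loxodromic elements.

### 2.3 Frames

A *frame* is a $\Gamma$-conjugate $F=(a,b)$ of the image of a standard pair of some $P_k$. It is an *$\alpha$-frame* if $a=\alpha$. Its *basis* is $(1,a,b,ab)$. Let $n$ be the number of frames modulo $\Gamma$.

Choose equivariantly a base point $x_F\in\mathbb H^3$ that lies over some $f_s(S)$ and is moved a bounded distance by $a$ and $b$. By §2.1, the basis and its dual basis are bounded in coordinates centred at $x_F$. It follows that every point moved a bounded distance by both $a$ and $b$ is at bounded distance from $x_F$.

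By the Margulis lemma the injectivity radius at $x_F$ is bounded below. Hence only boundedly many frames have base points in a ball of bounded radius. Fix a Margulis constant for which all base points are thick.

The thick–thin decomposition of $\sigma_s$ gives the following, for each small $\delta>0$.

**(T)** *For $s\in[s_k,s_{k+1}]$, the surface $f_s(S)$ is covered by boundedly many sets of three kinds: balls of radius $C_\delta$ about base points of standard pairs of $P_k$; $\delta$-thin tubes about curves of $P_k$; and $\delta$-thin cusps.*

The surfaces remain connected when their cusps are removed, and tubes are compact and locally finite. So (T) has two consequences. First, away from the cusps, $f_0(S)$ lies in a compact set independent of the sweepout. Second, $n\to\infty$ as $K_1$ exhausts $M$.

In each of the two models of a move, fix the following standard pairs:

- two with a common first entry, on the two sides of a lift of the old curve;
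- two with a common first entry, on the two sides of a lift of the new curve;
- for each oriented boundary component, an old and a new pair with a common first entry representing it.

Call the first two pairs of frames $e_k^-$ and $e_k^+$. All entries are words of bounded length in the generators of $\pi_1\Sigma_k$.

Choose $R_1$ to bound the distances between base points in these lists, and between frames of one lifted pair of pants related by the bounded substitutions used below. The curves of $P_0$ have length bounded below. We may therefore also assume that each of them has frames on its two sides, with that curve as first entry, at distance at most $R_1$.

### 2.4 Coordinates along a short curve

Let $\alpha$ be a pants curve whose complex length $\lambda$, with $|\operatorname{Im}\lambda|\le\pi$, is small. Put
$$\nu=2\pi i/\lambda,\qquad\mu=|\nu|,\qquad W=\operatorname{Im}\nu>0.$$
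Use cylindrical coordinates $(\varrho,\zeta)$ about its axis, with $\zeta\in\mathbb C/2\pi i\mathbb Z$, so that $\alpha$ adds $\lambda$ to $\zeta$.

The base point of an $\alpha$-frame is moved by $\alpha$ a distance between $c$ and $C$, so it has $\varrho=\log\mu+O(1)$. Define its *position* to be $w=\zeta/\lambda\in\mathbb C/\nu\mathbb Z$. Conjugation by $\alpha$ adds $1$ to the position. The formula
$$\cosh d=\cosh\varrho\cosh\varrho'\cosh\operatorname{Re}(\zeta-\zeta')-\sinh\varrho\sinh\varrho'\cos\operatorname{Im}(\zeta-\zeta')$$
gives
$$c|w-w'|^2\le\cosh d(x_F,x_{F'})\le C(1+|w-w'|^2),\tag{2}$$
where the upper bound holds for $|w-w'|\le2\mu$.

Choose $D$ so that distance at most $R_1$ implies $|w-w'|\le D$. Then choose $R\ge R_1$ so that $|w-w'|\le D+1$ implies distance at most $R$.

An *edge* is a pair of frames, possibly equal, whose base points are at distance at most $R$. There are at most $Cn$ edges modulo $\Gamma$.

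## 3. Without holes, derivatives grow slowly

Assume that the conclusion of Theorem B fails. This means:

**(N)** *If $r_k\to0$ and $|t|<1$, then there are $t_k\to t$ with $\rho_{r_kt_k}$ discrete and faithful.*

Fix $\varepsilon\in(0,1)$. For an edge $e$, let $m_e(r)$ be the maximum of $|\operatorname{tr}\rho_t(g)|$ over $t\in B(r)$ and words $g$ of length at most four in its entries. Given $A$, call $e$ *controlled at $r$* if $m_e(r)\le A$ and both of its frames satisfy $|\operatorname{tr}\rho_t[a,b]-2|\ge1/A$ on $B(r)$. A frame $F$ is controlled if $(F,F)$ is.

If $F$ is controlled, then by (1) each $\rho_t$ has a conjugate in which the basis of $F$ and its dual are bounded by $C_A$. Let $T_{F,F'}(t)$ be the holomorphic matrix expressing the basis of $F'$ in that of $F$. We have
$$T_{F,F''}=T_{F,F'}T_{F',F''},\qquad\|T_{F,F'}(0)\|\le Ce^{d(x_F,x_{F'})}.$$
For a controlled edge, the trace form shows that $\|T_{F,F'}^{\pm1}\|\le C_A$ on $B(r)$.

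**Lemma 1.** *There is $A=A(\varepsilon)$ such that, for every $K\ge1$, the following holds for all $r\le r_0(\varepsilon,K)$. If $(F,F')$ is an edge, $F$ is controlled at $r$, and $\|T_{F,F'}\|\le H$ on $B(r)$ with $H\ge2$, then the edge is controlled at $e^{-\varepsilon}H^{-1/K}r$.*

*Proof.* All edges have $m_e(0)\le C$. By Schottky's theorem, a holomorphic function on the open unit ball that omits $(-2,2)$ and has modulus at most $C$ at $0$ is bounded on $B(e^{-\varepsilon})$ by some $A_0$. On the compact part of $\mathcal J$ with coordinates bounded by $A_0$, we have $|\operatorname{tr}[a,b]-2|\ge a_0>0$. Take $A>\max(A_0,1/a_0)$.

We claim that for each fixed $H_1$ and all small $r$, the bound $m_e(r)\le H_1$ implies control at $e^{-\varepsilon}r$. Otherwise take counterexamples $e_k$ with $r_k\to0$. Commutation is transitive on $\Gamma\smallsetminus\{1\}$, so each nontrivial word $g$ fails to commute with some entry $g'$. For $g$ of length at most four, the maps
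$$t\mapsto(\operatorname{tr}\rho_{r_kt}(g),\ \operatorname{tr}\rho_{r_kt}(g'),\ \operatorname{tr}\rho_{r_kt}(gg'))$$
are uniformly bounded, because traces are polynomials in the traces of words of length at most three. Along a subsequence they converge, and by (N) the limits take values in $\mathcal J$. The same holds for the trace triples of the two frames. The limits satisfy the bounds $A_0$ and $a_0$, so $e_k$ is controlled for large $k$. This proves the claim.

The hypotheses of the lemma give $m_e(r)\le H^{C_A}$. Put $K'=C_AK$ and $H_1=Ae^{\varepsilon K'}$. If $m_e(r)\le H_1$ we are done. Otherwise choose $r'<r$ with $m_e(r')=H_1$. By the claim, $e$ is controlled at $e^{-\varepsilon}r'$. Since $\log m_e$ is convex in $\log r$, its slope beyond $r'$ is at least $K'$. Hence $(r/r')^{K'}\le H^{C_A}$, that is, $r'\ge H^{-1/K}r$. ∎

We now choose constants in this order: $A$ from Lemma 1; a small $\lambda_0$; a large $H_0$; a number $K\ge40/\varepsilon$ with $H_0^{1/K}\le e^\varepsilon$; and a small $r_0$. None depends on the sweepout. Call a pants curve *short* if $|\lambda|\le\lambda_0$.

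The next lemma carries control once around a Margulis tube.

**Lemma 2.** *Let $\alpha$ be short and $r\le r_0$. Suppose that $F$ and $F''$ are joined by a chain of at most $C(1+W)$ edges controlled at $r$, through $\alpha$-frames whose positions are pairwise within $W+D+1$. Suppose that $F^*=\alpha^NF\alpha^{-N}$, where $\bigl||N|-|\operatorname{Re}\nu|\bigr|\le1$, and that $(F'',F^*)$ is an edge.*

*Then this edge is controlled at a radius $r_3\le r$ with $\log(r/r_3)\le\varepsilon(W+\log\mu)$. Moreover $|\operatorname{tr}\rho_t(\alpha)-\operatorname{tr}\rho_0(\alpha)|\le|\lambda|^2$ on $B(r_3)$.*

*Proof.* **Step 1.** The matrix $T_{F,F''}$ is a product of $l\le C(1+W)$ matrices bounded by $C_A$ on $B(r)$. By (2), every product of consecutive factors has norm at most $P_0=C(2+W)^2$ at $t=0$. If each factor changes by at most $1/(lP_0)$, expanding the product bounds it by $P_0(1+1/l)^l\le3P_0$.

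Put $P=C_A(2+W)^3$ with $C_A$ large, and $r_1=r/P$. The Schwarz lemma now gives $\|T_{F,F''}^{\pm1}\|\le P$ on $B(r_1)$.

**Step 2.** Let $\phi(s)$ be the maximum of $|\operatorname{tr}\rho_t(\alpha)-\operatorname{tr}\rho_0(\alpha)|$ on $B(s)$. Let $r_2\le r_1$ be maximal with $\phi(r_2)\le|\lambda|^2/100$. On $B(r_2)$ the trace is $\pm2\cosh(\lambda_t/2)$, where $\lambda_t$ is holomorphic and $|\lambda_t-\lambda|\le|\lambda|/10$. Up to signs,
$$\rho_t(\alpha)^N=U_N\rho_t(\alpha)-U_{N-1},\qquad U_j=\frac{\sinh(j\lambda_t/2)}{\sinh(\lambda_t/2)}.$$
Since $|N\lambda_t|\le C$, both coefficients are at most $C\mu$. The matrix $T_{F,F^*}$ represents conjugation by $\rho_t(\alpha)^N$. Therefore $\|T_{F'',F^*}\|\le P^2\mu^2$ on $B(r_2)$. By Lemma 1 the edge is controlled at
$$r_3=e^{-\varepsilon}(P\mu)^{-2/K}r_2.$$

**Step 3.** It remains to bound $r_1/r_2$, and we may assume $r_2<r_1$. The Schwarz lemma gives $r_1/r_2\le CA\mu^2$. If $P^4\ge\mu$, this is at most $P^9$.

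Suppose instead that $P^4<\mu$, so that $|N|\ge\mu/2$. On $B(r_3)$ the newly obtained control gives $\|T_{F,F^*}\|\le C_AP$. Hence $|U_N|\le P^2\le\mu^{1/2}$, and so $|\sinh(N\lambda_t/2)|\le C\mu^{-1/2}$. By connectedness, $N\lambda_t/2$ stays within $C\mu^{-1/2}$ of a single point of $\pi i\mathbb Z$. Thus $|\lambda_t-\lambda|\le C\mu^{-3/2}$ and $\phi(r_3)\le C\mu^{-5/2}$.

For small $\lambda_0$ it follows that $\phi(r_2)/\phi(r_3)\ge\mu^{1/3}$, while $\phi(r_1)/\phi(r_2)\le\mu^3$. Convexity of $\log\phi$ in $\log s$ gives $\log(r_1/r_2)\le9\log(r_2/r_3)$.

In both cases
$$\log(r/r_3)\le10+30\log P+(20/K)\log\mu.$$
We have $10+30\log P\le\varepsilon W+C_{A,\varepsilon}$. So the required bound holds once $\lambda_0$ is small in terms of $A$ and $\varepsilon$. ∎

**Proposition 3.** *Every sweepout admits a radius $r$ and a set $\mathcal A$ of conjugacy classes of short pants curves such that, with $\Lambda=\sum_{\alpha\in\mathcal A}\log(1/|\lambda_\alpha|)$:*

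1. *$\log(1/r)\le C\varepsilon(n+\Lambda)+C_\varepsilon$;*
2. *every $e_k^+$ is controlled at $r$;*
3. *$|\operatorname{tr}\rho_t(\alpha)-\operatorname{tr}\rho_0(\alpha)|\le|\lambda_\alpha|^2$ on $B(r)$ for all $\alpha\in\mathcal A$.*

*Proof.* Call $r$ *stable* if every edge controlled at $e^{-2\varepsilon}r$ is already controlled at $r$. Start at $r_0$, and replace $r$ by $e^{-2\varepsilon}r$ whenever it is unstable. Each replacement controls a new orbit of edges, so this happens at most $Cn$ times in all. At a stable radius, Lemma 1 gives:

**(S)** *An edge $(F,F')$ is controlled whenever $F$ is controlled and $\|T_{F,F'}\|\le H_0$ on $B(r)$.*

Call two $\alpha$-frames *connected* if they are joined by a chain of controlled edges of length at most $R_1$ between $\alpha$-frames. We seek a stable radius at which the following holds.

**(P)** *For each pants curve $\alpha$, connected $\alpha$-frames at distance at most $R_1$ form a controlled edge.*

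**Curves that are not short.** Here bounds may depend on $\lambda_0$ and $A$. The base points lie at bounded distance from the axis of $\alpha$, and its translation length is bounded above and below. So there are boundedly many $\alpha$-frames modulo $\langle\alpha\rangle$. Removing loops in this quotient turns a chain from $F$ to $F'$ into a bounded chain from $F$ to $\alpha^jF'\alpha^{-j}$, with $j$ bounded. Thus (S) gives (P) for $\alpha$, provided $H_0$ is large.

**Short curves.** Form a graph whose vertices are pairs $(F,w)$, where $F$ is an $\alpha$-frame and $w\in\mathbb C$ is a lift of its position with $0\le\operatorname{Re}w<1$. Any lift can be normalised in this way by conjugating by a power of $\alpha$. The *height* of a vertex is $\operatorname{Im}w$. Join two vertices if their heights differ by at most $D$ and their frames form a controlled edge.

Let $\tau(F,w)$ be the normalisation of $(F,w+\nu)$. This raises height by $W$. At a stable radius, (S) shows that $\tau$ is a graph automorphism, since the normalising powers at two vertices differ by at most one.

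By (S) again, two vertices with a common neighbour are adjacent if their heights differ by at most $D$. So along a shortest path the height is monotone, and changes by more than $D$ every two steps. In particular, vertices in one component whose heights differ by at most $D$ are adjacent.

Suppose that (P) fails for $F,F'$. Normalise lifts of their positions at distance at most $D$, obtaining vertices $u,u'$. By (S) these are not adjacent, so they lie in different components. Also by (S), the chain joining $F$ to $F'$ lifts to a path from $u$ to some $\tau^ju'$. Hence $j\ne0$, and the component of $u$ is not $\tau$-invariant.

This path contains a vertex $u''$ whose height is within $D$ of that of $\tau^{\pm1}u$, the sign being that of $j$. Apply Lemma 2 to a shortest path from $u$ to $u''$. After shrinking the radius, $u''$ is joined to $\tau^{\pm1}u$. Put $\alpha$ in $\mathcal A$, pass to a stable radius, and repeat while (P) fails.

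**The cost.** After this operation the component of $u$ is $\tau$-invariant. The heights on the $\tau$-translates of the path from $u$ to $u''$ meet every closed interval of length $D$. So some vertex with height in $[0,D]$ has passed, permanently, from a non-invariant component to an invariant one. There are at most $C$ vertices with such heights. Hence each class $\alpha$ is treated at most $C$ times.

The same observation shows that there are at least $W_\alpha/D$ orbits of $\alpha$-frames, so $\sum_{\mathcal A}W_\alpha\le Dn$. The process therefore stops at a stable radius satisfying (P), and Lemma 2 gives assertions 1 and 3.

**Following the moves.** We prove by induction on $k$ that all standard pairs of $P_k$ are controlled, and that for each lifted curve $\alpha$ of $P_k$, the $\alpha$-frames of the two adjacent pants are all connected.

Within one lifted pair of pants, standard pairs are related by sequences of bounded substitutions, which can be chosen to preserve a common first entry. So by (S), if one of them is controlled then all are, and those with the same first entry are connected.

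For $k=0$ the edges required have base points over a fixed compact set. They belong to a finite list modulo $\Gamma$, independent of the sweepout, and are controlled if $r_0$ is small.

For the inductive step, (P) shows that $e_k^-=(F,F')$ is controlled. If $\Sigma_k$ is a four-holed sphere, the entries of $F$ and $F'$ generate its group. If it is a one-holed torus, its group is generated by $F$ and an element $g$ conjugating a standard pair of the same lifted pants to $F'$. Conjugation by $\rho_t(g)$ is then bounded, so $\rho_t(g)$ is bounded, having determinant one.

In either case the generators of $\pi_1\Sigma_k$ have coordinates at most $C_A$ in the basis of $F$. By (S), all the frames listed for this move, and the edges between them, are controlled. This controls $e_k^+$ and connects the new boundary frames to the old ones. The induction is complete, and it proves assertion 2. ∎

## 4. The geometry forces fast growth

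### 4.1 Deformations from 2-forms

Let $E\to M$ be the flat $\mathfrak{sl}_2\mathbb C$-bundle with its canonical Hermitian metric. Forms take values in $E$, and wedge products are contracted with the trace form.

The Matsushima–Murakami–Raghunathan estimate says that $(\Delta a,a)\ge c\|a\|^2$ for compactly supported forms of degree one or two, on any complete hyperbolic 3-manifold [MP, §2]. So for each smooth, closed, compactly supported 2-form $z$, the form $\omega_z=d^*\Delta^{-1}z$ satisfies
$$d\omega_z=z,\qquad\|\omega_z\|_2\le C\|z\|_2.$$

Suppose that $z$ is supported in $\mathcal E$. Integrating along $(0,\infty)$ gives a second primitive $\eta_z$, supported on and above the support of $z$. On high levels it equals a closed compactly supported form $u_z$ on $S$. By Stokes' theorem, $u_z$ is Poincaré dual, up to sign, to the functional $a\mapsto\int z\wedge a$ on $H^1(\mathcal E;E)$.

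The form $a_z=\omega_z-\eta_z$ is closed on $M$. It equals $\omega_z$ near a fixed compact core, so its cohomology class has norm at most $C\|z\|_2$.

For a loop $\gamma$ with holonomy $g$, the matrix $Z_\gamma=g-g^{-1}$ defines a parallel section along $\gamma$. The *period* $\int_\gamma\operatorname{tr}(Z_\gamma a)$ of a closed form $a$ is twice the derivative of $\operatorname{tr}g$ along $[a]$.

The periods of $a_z$ on parabolics vanish. Indeed, $a_z=\omega_z$ deep in each cusp. At height $y$ in the upper half-space, both $|Z_\gamma|$ and the length of the horocyclic loop are $O(1/y)$. A nonzero period would force the mean of $|a_z|^2$ on these loops to be at least $cy^4$. This contradicts square-integrability against $y^{-3}dy$.

By hypothesis, $[a_z]$ is therefore the image of some $v_z\in\mathbb C^d$ with $|v_z|\le C\|z\|_2$. This is our only use of the hypothesis on the derivative.

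Define $\xi_z(v)=\int z\wedge a$, where $a$ represents the image of $v$. Stokes' theorem for $L^2$ forms on a complete manifold gives $\int z'\wedge\omega_z=\int z\wedge\omega_{z'}$. Hence
$$\xi_{z'}(v_z)-\xi_z(v_{z'})=\int d(\eta_z\wedge\eta_{z'})=\pm\int_Su_z\wedge u_{z'}.\tag{3}$$

**Lemma 4.** *Let $z$ be supported in a connected set $U$ that misses $f_0(S)$ and $f_s(S)$. Suppose that some point of $U$ is not met by the sweepout during $[0,s]$, and that $f_0^*\eta_z=0$. Then $f_s^*\eta_z$ is exact.*

*Proof.* Let $\Phi$ be the sweepout on $S\times[0,s]$, slightly smoothed. It has degree zero over $U$, and $\Phi^*\eta_z$ has compact support. For every closed 1-form $a$ on $\mathcal E$,
$$\int_Sf_s^*\eta_z\wedge f_s^*a=\pm\int\Phi^*(z\wedge a)=0.$$
Since $f_s$ is a homotopy equivalence to $\mathcal E$, Poincaré duality gives the result. ∎

### 4.2 Sites

Take $r$ and $\mathcal A$ from Proposition 3. We use two kinds of *site*:

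- the points of a maximal 1-separated subset of the projected base points, of which there are at least $cn$;
- the Margulis tubes of the curves in $\mathcal A$.

The *centre* of a site is the point itself or the core geodesic. Put $b_j=1$ for a point site and $b_j=1/|\lambda_\alpha|$ for a tube. Give site $j$ the weight $\log(1+b_j)$. Discard the sites meeting a large fixed compact set. The remaining weight is at least $c(n+\Lambda)-C$.

We assign to each site $j$ a move $k(j)$ whose generating loops lie at bounded distance from the site, in such a way that the centre is not met before time $s_{k(j)}$.

For a tube, take the first $k$ for which $P_k$ contains a curve representing $\alpha^{\pm1}$. This is the new curve of move $k$. By (T), the core is not met earlier.

For a point, consider the first time it is met. By (T), it is then at bounded distance from a base point of a current pair of pants. Take the first move that created this pair of pants. Its loops are at bounded distance from that base point, by §2.3. In both cases the sites arising from $P_0$ have been discarded.

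Let $\beta$ be the new curve of move $k(j)$. The two bases in $e^+_{k(j)}$ are uniformly nondegenerate, and $\|Z_\beta\|\ge c$ at their base points. So we can choose $p$ in the first basis and $q$ in the second with
$$|\operatorname{tr}(p(Z_\beta q-qZ_\beta))|\ge c.$$
Put $\gamma=pq$, and represent $\beta$ and $\gamma$ by loops of bounded length on the surface at time $s_{k(j)}$.

Let $z_j'$ be a Thom form of a smoothing of $\gamma$, tensored with $Z_\gamma$ and supported within distance $1$ of $\gamma$. Integration against it computes the period on $\gamma$. For a point site, define $z_j$ in the same way from $\beta$. These forms can be chosen with bounded $L^2$ norm, because the loops have bounded length and the injectivity radius near them is bounded below.

For a tube, let $z_j$ be $b_j$ times a rotationally symmetric Thom form of the core, of radius $1$, tensored with $Z_\beta$. Near the core $|Z_\beta|\le C|\lambda_\alpha|$, so again $\|z_j\|_2\le C$.

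Up to sign, the class $u_{z_j}$ is $b_j$ times the infinitesimal twist along $\beta$ generated by $Z_\beta$ (compare [G]). This twist fixes the pants group on one side of the lift of $\beta$ and conjugates the group on the other side. The derivative of $\operatorname{tr}(pq)$ along it is $\pm\operatorname{tr}(p(Z_\beta q-qZ_\beta))$. Thus
$$\Bigl|\int_Su_{z_j}\wedge u_{z_j'}\Bigr|\ge cb_j.\tag{4}$$
On the other hand, assertions 2 and 3 of Proposition 3 and Cauchy's estimate give
$$\|\xi_{z_j}\|,\ \|\xi_{z_j'}\|\le C_\varepsilon/r.\tag{5}$$

Let $U_j$ be a neighbourhood of the site, of fixed radius, containing the two loops and the two supports. For a tube it also contains a homotopy from $\beta$ to the core. Because of the sites we discarded, $f_0(S)$ misses $U_j$ and the supports of $\eta_{z_j}$ and $\eta_{z'_j}$.

Draw an arrow from $i$ to $j\ne i$ if the surface at time $s_{k(i)}$ comes within distance $1$ of $U_j$. By (T), the out-degrees are bounded. The underlying graph therefore has bounded chromatic number.

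Keep a colour class of greatest weight, and number its sites $1,\dots,J$ in order of their times $s_{k(j)}$. Then $J\le2n$ and
$$\sum_{j\le J}\log(1+b_j)\ge c(n+\Lambda)-C.\tag{6}$$
For $i\ne j$, the supports of $z_j$ and $z_j'$ miss $U_i$. Indeed, each support lies either within distance $1$ of the surface at time $s_{k(j)}$, or deep inside the tube $j$.

### 4.3 Proof of Theorem B

Let $i<j$ and $z\in\{z_j,z_j'\}$. Lemma 4, applied with $U=U_j$, shows that $\eta_z$ is exact on the surface at time $s_{k(i)}$. It is also closed on $U_i$. Its integrals against $z_i$ and $z_i'$ are thus multiples of periods on loops in that surface, and they vanish. Therefore
$$\xi_{z_i}(v_z)=\int z_i\wedge\omega_z,\qquad\xi_{z_i'}(v_z)=\int z_i'\wedge\omega_z.$$

Define Hermitian forms on $\mathbb C^d$ by
$$Q_j(v)=|v|^2+\sum_{i\le j}\bigl(|\xi_{z_i}(v)|^2+|\xi_{z_i'}(v)|^2\bigr).$$
Different sites have disjoint supports. So Cauchy–Schwarz gives
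$$Q_{j-1}(v_z)\le C+C\|\omega_z\|_2^2\le C.$$
By (3) and (4), one of the two choices of $z$ has $Q_j(v_z)-Q_{j-1}(v_z)\ge cb_j^2$. Since $Q_j\ge Q_{j-1}$, it follows that
$$\det Q_j\ge(1+cb_j^2)\det Q_{j-1}.$$

By (5), $\det Q_J\le(1+C_\varepsilon n/r^2)^d$. Combining this with (6) and Proposition 3 gives
$$c(n+\Lambda)\le C_\varepsilon+C\log n+C\varepsilon(n+\Lambda).$$
Here $c$ and $C$ are independent of $\varepsilon$. Choose $\varepsilon<c/(2C)$, and then take sweepouts with $n\to\infty$. This is a contradiction, so (N) is false. ∎

## 5. Proof of Theorem A

### Positive certificates

Fix generators of $\Gamma$ and a point $o\in\mathbb H^3$. For an integer $n\ge1$ put
$$D_n(\rho)=\{x:d(x,o)\le d(x,\rho(g)o)\text{ whenever }|g|\le n\}.$$
In the hyperboloid model these are linear inequalities whose coefficients are real polynomials in $\rho$. Let $Y_n'$ be the set of $\rho$ such that:

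- the points $\rho(g)o$ with $|g|\le n$ are distinct;
- if $g$ labels a side of $D_n(\rho)$, then $\rho(g)^{-1}$ maps that side onto the side labelled $g^{-1}$;
- each edge cycle has total angle $2\pi$, and its word is trivial in $\Gamma$;
- each generator of $\Gamma$ is a product of at most $n$ side labels.

Let $Y_n$ be the interior of $Y_n'$ in $\mathcal R$. The word problem in $\Gamma$ is solvable, so quantifier elimination shows that $Y_n$ is semi-algebraic and computable.

For $\rho\in Y_n'$ the pairings preserve distance from $o$, so the glued manifold is complete. By Poincaré's polyhedron theorem, the group presented by the pairings and edge cycles maps isomorphically onto a discrete group with fundamental polyhedron $D_n(\rho)$. This isomorphism factors through a surjection onto $\Gamma$. Hence $\rho$ is discrete and faithful, and $D_n(\rho)$ is its Dirichlet polyhedron. In particular the sets $Y_n$ increase.

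Now let $\rho$ be discrete, faithful and geometrically finite, with no parabolics beyond those of $G$. We show that it lies in some $Y_n$. By Marden's stability theorem [Ma], any $\rho_k\to\rho$ in $\mathcal R$ are eventually conjugate to $\rho$ by quasiconformal maps of the closed ball tending to the identity. Thus $\rho_k(g)o\to\rho(g)o$ in the closed ball, uniformly in $g$. It suffices to show that the side labels of the Dirichlet polyhedra of the $\rho_k$ lie in a finite set.

Suppose that distinct elements $g_k$ label sides. Then there are open balls, with centres $y_k$, that contain no point of $\rho_k(\Gamma)o$ and have $o$ and $\rho_k(g_k)o$ on their boundaries. Along a subsequence, $\rho_k(g_k)o$ tends to a limit point $\xi$ of $\rho(\Gamma)$. The balls tend to a horoball at $\xi$ containing no point of $\rho(\Gamma)o$. So $\xi$ is not conical, and is therefore a bounded parabolic point, with stabiliser $\Pi$.

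Write $g_k=p_kh_k$, where $p_k\in\Pi$ and $\rho(h_k)o$ stays away from $\xi$. Normalise so that $\rho_k(\Pi)$ acts by translations of the upper half-space. Both $o$ and $\rho_k(g_k)o$ are nearest to $y_k$ among their $\rho_k(\Pi)$-translates. Their projections to the span of the translations are thus a bounded distance apart. Hence the $p_k$ are bounded, contradicting $\rho_k(g_k)o\to\xi$.

So the increasing open sets $Y_n$ cover $\mathcal Q$, and part 1 follows.

### Negative certificates

Let $Z_n$ be the set of $\rho$ for which some $a,b\in\rho(\{g:|g|\le n\})$ satisfy
$$\operatorname{tr}[a,b]\ne2,\qquad\operatorname{tr}b\ne0,\qquad|\operatorname{tr}^2a-4|+|\operatorname{tr}[a,b]-2|<1.$$
The first two conditions exclude the elementary exceptions to Jørgensen's inequality [J]. So $\rho$ is indiscrete, proving part 2.

Conversely, let $\rho$ be faithful and indiscrete. Its image is not virtually solvable, so the Lie algebra of its closure spans $\mathfrak{sl}_2\mathbb C$ over $\mathbb C$. The image therefore contains pairs arbitrarily near the identity with $\operatorname{tr}[a,b]\ne2$. Hence $\rho$ lies in some $Z_n$.

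### The remainder is null

The variety $\mathcal R$ is smooth at $G$, and its tangent space there consists of all cocycles preserving the cusp traces to first order [K1, Theorem 8.44]. The dimension of this space of cocycles is upper semicontinuous in the Zariski topology. So the same statement holds outside a proper subvariety of $\mathcal R$.

Remove that subvariety. Remove also the countably many proper subvarieties on which a nontrivial element becomes $\pm1$, or a loxodromic element of $G$ acquires trace $\pm2$. The removed set is null.

Any remaining $\rho\notin\bigcup(Y_n\cup Z_n)$ is faithful, discrete and geometrically infinite, and Theorem B applies in a chart at $\rho$. So $\rho$ is not a density point of the closed set of discrete faithful representations. Lebesgue's density theorem proves part 3. ∎

## 6. Proof of Corollary C

**Part 1.** Points of $\partial\mathcal Q$ are discrete and faithful [J]. By §5, almost all such representations are geometrically finite without new parabolics. By Marden's theorem these are interior to their own quasiconformal deformation spaces, so they do not lie in $\partial\mathcal Q$.

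**Part 2.** Test whether $\rho\in Y_n\cup Z_n$ for $n=1,2,\dots$

**Part 3.** Take $G$ to be a Schottky group, so that $\mathcal R=(\mathrm{SL}_2\mathbb C)^k$. Almost every representation is dense, or discrete and faithful [Mi, Lemma 2.1]. Almost every one of the latter is convex cocompact by §5, and so is Schottky.

**Part 4.** Apply the argument to the holonomy family of projective structures on the given surface $X$. On the closure of the Bers embedding the holonomy is discrete and faithful. Outside countably many analytic hypersurfaces, a boundary group has no parabolics. Its quotient $M\cong X\times\mathbb R$ then has conformal boundary $X$ and one degenerate end [Be]. It suffices to check that the classes $[a_z]$ of §4.1 are tangent to the family.

The derivative of holonomy is injective. Its image $V$ consists of the classes of the forms
$$\theta=\psi(\zeta)\,(w-\zeta)^2\partial_w\,d\zeta,$$
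where $\psi$ is a holomorphic quadratic differential and $\zeta$ is a projective coordinate [H]. These forms have type $(1,0)$ and $V$ has half the dimension of $H^1(X;E)$, so $V$ is Lagrangian.

Pull $\theta$ back to a collar $X\times(0,1]$ of the conformal boundary, with coordinate $y$ comparable to Euclidean height. Then $|\theta|=O(y^2)$, and the volume form is comparable to $y^{-3}dy$ times an area form. So $\theta$ is square-integrable on the collar, as is $a_z$.

The number $\int_{X\times\{y\}}a_z\wedge\theta$ is thus integrable against $dy/y$. It is also independent of $y$, so it is zero. Hence $[a_z]\in V^\perp=V$. The conclusion of Theorem B holds, and the density theorem finishes the proof. ∎

**Remark.** The Geometric Recognition Problem of [E] asks whether $\rho$ lies in the particular component $\mathcal Q$ of $\bigcup Y_n$. When $\bigcup Y_n$ has finitely many components, as for Schottky groups, Theorem A decides this almost everywhere. One fixes an algebraic point in each component and waits until $\rho$ lies in $Z_n$, or in the same component of $Y_n$ as one of these points. When there are infinitely many components, we still certify membership and decide discreteness almost everywhere, but we do not give a test for lying in a different component.

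## References

[A] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[Be] L. Bers, *On boundaries of Teichmüller spaces and on Kleinian groups I*, Ann. of Math. 91 (1970).

[Br] J. Brock, *The Weil–Petersson metric and volumes of 3-dimensional hyperbolic convex cores*, J. Amer. Math. Soc. 16 (2003).

[BB] J. Brock and K. Bromberg, *Geometric inflexibility and 3-manifolds that fiber over the circle*, J. Topol. 4 (2011).

[CG] D. Calegari and D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

[C1] R. Canary, *Ends of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 6 (1993).

[C2] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).

[E] A. Elzenaar, *Peripheral subgroups of Kleinian groups*, arXiv:2508.00297.

[G] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

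[H] J. Hubbard, *The monodromy of projective structures*, Ann. of Math. Stud. 97 (1981).

[J] T. Jørgensen, *On discrete groups of Möbius transformations*, Amer. J. Math. 98 (1976).

[JK] T. Jørgensen and P. Klein, *Algebraic convergence of finitely generated Kleinian groups*, Quart. J. Math. 33 (1982).

[K1] M. Kapovich, *Hyperbolic Manifolds and Discrete Groups*, Birkhäuser, 2001.

[K2] M. Kapovich, *Discreteness is undecidable*, Internat. J. Algebra Comput. 26 (2016).

[K3] M. Kapovich, *Geometric algorithms for discreteness and faithfulness*, Contemp. Math. 783 (2023).

[Ma] A. Marden, *The geometry of finitely generated Kleinian groups*, Ann. of Math. 99 (1974).

[Mc] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton, 1996.

[MP] P. Menal-Ferrer and J. Porti, *Twisted cohomology for hyperbolic three manifolds*, Osaka J. Math. 49 (2012).

[Mi] Y. Minsky, *On dynamics of Out(Fₙ) on PSL₂(ℂ) characters*, Israel J. Math. 193 (2013).

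[R] R. Riley, *Applications of a computer implementation of Poincaré's theorem on fundamental polyhedra*, Math. Comp. 40 (1983).

[S] D. Sullivan, *Quasiconformal homeomorphisms and dynamics II*, Acta Math. 155 (1985).
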